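\documentclass[12pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\He}{\mathbb H}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Le}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fl}{fl}

\title{Carnot rectifiability without density bounds, and the failure of the tangent criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph*{Abstract}
Antonelli, Le Donne and Merlo characterised biLipschitz rectifiability with respect to a Carnot group by means of Alberti representations and of Pansu differentiability, for measures with positive lower density and finite upper density. We remove both bounds. It is enough that the upper density is positive, or that the charts have countable fibres. The main step is that an injective Lipschitz map into a Carnot group with a full set of independent Alberti representations splits into biLipschitz pieces.

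We also disprove their conjectured characterisation by tangents. We construct a geodesic, locally Ahlfors $4$-regular distance on $\R^3$ whose tangent at every point is the first Heisenberg group, and for which no set of positive measure is biLipschitz equivalent to a subset of that group.

\tableofcontents

\section{Introduction}

\subsection{Alberti representations and rectifiability}
An Alberti representation writes a measure as a superposition of measures carried by curve fragments. Bate \cite{BateJAMS} showed that such representations describe the spaces in which Cheeger's differentiation theorem \cite{Cheeger} holds. Bate--Li \cite{BateLi} then proved that a measure with $n$ independent representations is $n$-rectifiable, provided its $n$-dimensional lower density is positive and its upper density is finite.

The lower density bound was removed by Bate--Weigt \cite{BateWeigt}. They show that it holds automatically for sets of finite $\Ha^n$-measure with $n$ independent representations, and then they apply \cite{BateLi}. Their tool is a quantitative form of the theorem of De Philippis--Rindler \cite{DPR}, and their main difficulty is that the measure is not known to be asymptotically doubling. In another direction, Bate \cite{BateInv} proved that a set of finite $\Ha^n$-measure and positive lower density is rectifiable if, at almost every point, its tangents are uniformly biLipschitz equivalent to $\R^n$.

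\subsection{Carnot groups as models}
Rectifiability modelled on a Carnot group $\G$ goes back to Pauls \cite{Pauls}. Sub-Riemannian manifolds with constant nilpotentization $\G$ are biLipschitz $\G$-rectifiable, by Le Donne--Young \cite{LDY}, while Le Donne--Li--Rajala \cite{LLR} showed that Lipschitz and biLipschitz parametrisations lead to different notions.

Antonelli--Le Donne--Merlo \cite[Theorem 1.1]{ALM} extended the theorem of Bate--Li to every Carnot group. If $Q$ is the homogeneous dimension of $\G$, each of their criteria assumes, on the pieces of a countable decomposition, that
\begin{equation}\label{eq:twosided}
0<\Theta^Q_*(\mu,x)\le\Theta^{Q,*}(\mu,x)<\infty\qquad\text{for $\mu$-almost every $x$.}
\end{equation}
Here $\Theta_*^Q$ and $\Theta^{Q,*}$ are the lower and upper limits of $r^{-Q}\mu(B(x,r))$ as $r\to0$. To our knowledge, \eqref{eq:twosided} had not been relaxed for any non-Abelian group.

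They also conjectured the analogue of \cite{BateInv}, see \cite[Conjecture 7.1]{ALM}. The conjecture predicts that a Borel set $E$ in a complete metric space, with $0<\Ha^Q(E)<\infty$, is biLipschitz $\G$-rectifiable if at almost every $x$ the measure $\Ha^Q\llcorner E$ has positive lower density and all its pointed measured Gromov--Hausdorff tangents are supported on spaces $K_x$-biLipschitz equivalent to $\G$.

\subsection{Main results}
Throughout, $(X,d,\mu)$ is a complete separable metric space with a Radon measure, and $\G$ is a Carnot group of rank $n_1$ and homogeneous dimension $Q$. A \emph{covering} is a countable family of Borel sets whose union has full $\mu$-measure. The other notions used below are recalled in Section \ref{sec:prel}.

\begin{definition}[Rectifiable measure]
The measure $\mu$ is \emph{$\G$-rectifiable} if $\mu\ll\Ha^Q$ and there is a covering by biLipschitz images of compact subsets of $\G$.
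\end{definition}

This is item (i) of \cite[Theorem 1.1]{ALM} after a $\mu$-null set has been removed from $X$. Such a removal must be allowed, since the other criteria do not see $\mu$-null sets.

\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{itemize}
\item[(i)] $\mu$ is $\G$-rectifiable.
\item[(ii)] $\Theta^{Q,*}(\mu,\cdot)>0$ $\mu$-almost everywhere, and for every Carnot group $\He$ there is a covering $\{U_i\}$ such that each $(U_i,d,\mu)$ is a $(\G,\He)$-differentiability space.
\item[(iii)] The condition in (ii) holds for one Carnot group $\He$.
\item[(iv)] $\Theta^{Q,*}(\mu,\cdot)>0$ $\mu$-almost everywhere, and there are a covering $\{U_i\}$ and Lipschitz maps $\varphi_i:U_i\to\G$ such that $\mu\llcorner U_i$ has $n_1$ $\varphi_i$-independent Alberti representations.
\item[(v)] $\mu\ll\Ha^Q$, and there is a covering by sets of finite $\Ha^Q$-measure, each of which satisfies David's condition for some Lipschitz map into $\G$.
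\item[(vi)] There are a covering $\{U_i\}$ and Lipschitz maps $\varphi_i:U_i\to\G$ such that $\mu\llcorner U_i$ has $n_1$ $\varphi_i$-independent Alberti representations and $\varphi_i^{-1}(p)$ is countable for Haar-almost every $p\in\G$.
\end{itemize}
Each of them implies \eqref{eq:twosided}. In (ii)--(iv), the hypothesis on $\Theta^{Q,*}$ may be replaced by the hypothesis that $\mu$ is concentrated on a set of $\sigma$-finite $\Ha^Q$-measure.
\end{theorem}

For $\G=\R^n$ this gives a proof of the theorem of Bate--Weigt that does not pass through \cite{BateLi}. Criterion (vi) involves neither densities nor the Hausdorff measure of $X$, and we have not found it in the literature even for $\R^n$. Some restriction on the size of $X$ or of the fibres is necessary, see Remark \ref{rem:sharp}.

Theorem \ref{thm:main} rests on the following result, which has no size hypothesis. It identifies the part of the space on which $\varphi$ has biLipschitz pieces.

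\begin{theorem}\label{thm:structure}
Let $U\subset X$ be Borel and $\varphi:U\to\G$ Lipschitz, and suppose that $\mu\llcorner U$ has $n_1$ $\varphi$-independent Alberti representations. Put $U^+:=\{x\in U:\Theta^{Q,*}(\mu,x)>0\}$.
\begin{itemize}
\item[(i)] $\varphi_\sharp(\mu\llcorner U)$ is absolutely continuous with respect to Haar measure, and $\mu\llcorner U\ll\Ha^Q$.
\item[(ii)] Up to a set that is null for both $\mu$ and $\Ha^Q$, the set $U^+$ is a countable union of compact sets on which $\varphi$ is biLipschitz. Moreover, \eqref{eq:twosided} holds on $U^+$.
\item[(iii)] If a Borel set $A\subset U$ meets Haar-almost every fibre of $\varphi$ in a countable set, then $\mu(A\setminus U^+)=0$.
\end{itemize}
\end{theorem}

Item (i) is not new. It follows from the work of De Philippis--Marchese--Merlo--Pinamonti--Rindler \cite{DMMPR}, as explained in \cite[Section 5]{ALM}; see also \cite{DGMV} for related results. We include a proof because it takes a few lines from our lemmata.

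The idea for (ii) and (iii) is to make $\varphi$ injective first, by the Lusin--Novikov theorem, and then to work in $\G$, where the measure is doubling. For a $1$-Lipschitz function $g$ on $X$, the representations show that suitable truncations of $g\circ\varphi^{-1}$ have small horizontal derivatives in a weak norm. A constancy lemma then shows that $g\circ\varphi^{-1}$ oscillates by $O(r)$ on most of a ball of radius $r$. The estimate is uniform in $g$, so summing over scales gives a Lipschitz bound for $\varphi^{-1}$. The constancy lemma is a version of Allard's \cite{Allard}, proved by the argument of \cite{DPR,DMMPR}. Applying an estimate of this kind to push-forwards of $\mu$ multiplied by Lipschitz cut-offs is an idea of \cite{BateWeigt}.

Our last result shows that the condition on tangents cannot be added to the list in Theorem \ref{thm:main}. Let $\He^1$ be the first Heisenberg group, with its sub-Riemannian distance.

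\begin{theorem}\label{thm:example}
There are a proper geodesic distance $d$ on $\R^3$ inducing the usual topology, a Radon measure $\mu$, and a constant $v>0$ with the following properties.
\begin{itemize}
\item[(i)] $r^{-4}\mu(B_d(p,r))\to v$ as $r\to0$, locally uniformly in $p$. In particular, $\mu$ is comparable to $\Ha^4$.
\item[(ii)] For every $p$, the spaces $(\R^3,d/r,p)$ converge to $\He^1$ in the pointed Gromov--Hausdorff sense as $r\to0$.
\item[(iii)] Every subset of $(\R^3,d)$ that is biLipschitz equivalent to a subset of $\He^1$ is $\Ha^4$-null.
\end{itemize}
Consequently, \cite[Conjecture 7.1]{ALM} is false for $\G=\He^1$.
\end{theorem}

Earlier examples are of a different nature. In \cite{ALD} the tangent group varies with the point. The distances of \cite{LLR} are obtained by adding shortcuts to $\He^1$, and the non-smooth sub-Riemannian structures of \cite{EBLD} are built to have tangents that are not Carnot groups. As in \cite{LLR}, we modify the space along finer and finer nets, but what we modify is the contact distribution. Each modification has nontrivial holonomy and preserves the total four-dimensional volume. The two requirements are compatible because the second variation of the volume is negative in the direction of a CR function. The modifications become smaller and smaller, which gives (ii). Each is repeated at so many scales that a biLipschitz piece would contradict the Heisenberg version of Dorronsoro's theorem, due to F\"assler--Orponen \cite{FO}.

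\section{Preliminaries}\label{sec:prel}
This section fixes the notation and states the known results that we use.

\subsection{Carnot groups}
We fix an orthonormal basis $e_1,\dots,e_{n_1}$ of the first stratum $V_1$ of $\G$. Let $X_1,\dots,X_{n_1}$ be the corresponding left-invariant fields, $\nabla\psi:=(X_j\psi)_j$, and let $\pi:\G\to V_1$ be the horizontal projection. The Carnot--Carath\'eodory distance is $d_c$, the dilations are $\delta_r$, and balls are open. The Haar measure $\Le$, a multiple of $\Ha^Q$, is normalised by $\Le(B(p,r))=r^Q$.

If $\psi\in C_c^\infty(\G)$, then $\Lip\psi=\|\nabla\psi\|_\infty$. If $\gamma$ is a Lipschitz map from a compact subset of $\R$ to $\G$, then almost everywhere on its domain
\begin{equation}\label{eq:chain}
(\psi\circ\gamma)'=\langle\nabla\psi\circ\gamma,(\pi\circ\gamma)'\rangle .
\end{equation}
Indeed, filling the gaps of $\gamma$ with geodesics produces a horizontal curve.

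We write $w*k(p):=\int w(q)k(q^{-1}p)\,d\Le(q)$.

\begin{proposition}[\cite{Folland,Stein}]\label{prop:CZ}
There are functions $k_1,\dots,k_{n_1}$, smooth away from $0$ and homogeneous of degree $1-Q$, and a constant $C$ such that, for all $w\in C_c^\infty(\G)$, all $i,j$ and all $t>0$,
\[
w=\sum_j(X_jw)*k_j,\qquad \Le(\{|(X_iw)*k_j|>t\})\le \frac{C}{t}\|w\|_{L^1}.
\]
\end{proposition}

Here $k_j=X_j^R\Gamma_0$, where $X_j^R$ is the right-invariant field associated with $e_j$ and $\Gamma_0$ is the fundamental solution of $\sum_jX_j^2$. For $Q\ge3$ see \cite[Section 2]{Folland}; otherwise $\G$ is $\R$ or $\R^2$ and $\Gamma_0$ is classical. One has $(X_iw)*k_j=w*X_i^Rk_j$, and the distribution $X_i^Rk_j$ is smooth away from $0$ and homogeneous of degree $-Q$. Convolution with it is bounded on $L^2$ \cite[Section 1]{Folland}, and therefore of weak type $(1,1)$ \cite[Chapter I, \S5]{Stein}.

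We also need the following consequence of the main theorem of \cite{FO}, with exponent $2$.

\begin{theorem}[F\"assler--Orponen]\label{thm:FO}
Let $G:\He^1\to\R^N$ be Lipschitz and compactly supported, and put
\[
\beta_G(p,t):=t^{-5}\inf\Big\{\int_{B(p,t)}|G-A\circ\pi|\ :\ A:\R^2\to\R^N\text{ affine}\Big\}.
\]
Then $\int_0^\infty\int_{\He^1}\beta_G(p,t)^2\,dp\,\frac{dt}{t}<\infty$.
\end{theorem}

\subsection{Alberti representations and differentiability spaces}
A \emph{fragment} is a biLipschitz map $\gamma$ from a nonempty compact subset of $\R$ to $X$. We normalise fragments by $\Lip\gamma\le2$. The set $\Gamma(X)$ of fragments is metrised by the Hausdorff distance between graphs.

\begin{definition}[Independent Alberti representations]
An \emph{Alberti representation} of $\mu\llcorner U$ consists of a Borel probability measure $\mathbb P$ on $\Gamma(X)$ and measures $\mu_\gamma\ll\Ha^1\llcorner\operatorname{im}\gamma$ such that, for each Borel set $A\subset U$, the function $\gamma\mapsto\mu_\gamma(A)$ is Borel and $\mu(A)=\int\mu_\gamma(A)\,d\mathbb P$.

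A \emph{cone} is a set $C=\{w\in V_1:\langle w,e\rangle\ge c|w|\}$ with $|e|=1$ and $0<c<1$. Given a Lipschitz map $\varphi:U\to\G$, the representation is \emph{in the $\varphi$-direction of $C$} if $(\pi\circ\varphi\circ\gamma)'(t)\in C\setminus\{0\}$ for $\mathbb P$-almost every $\gamma$ and almost every $t\in\gamma^{-1}(U)$. Representations are \emph{$\varphi$-independent} if they are in the $\varphi$-directions of cones $C_i$ such that any vectors $w_i\in C_i\setminus\{0\}$ are linearly independent.
\end{definition}

As in \cite{BateJAMS,BateWeigt}, the non-vanishing of the derivative is part of the definition; it is also used in \cite[Sections 5 and 6]{ALM}. Independent representations pass to Borel subsets of $U$. They also pass to every Radon measure that is absolutely continuous with respect to $\mu\llcorner U$, by multiplying each $\mu_\gamma$ by the density.

\begin{definition}[Differentiability space, \cite{ALM}]
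We call $(U,d,\mu)$ a \emph{$(\G,\He)$-differentiability space} if $\mu$-almost all of $U$ is covered by countably many Borel sets $V$, each with a Lipschitz map $\varphi:U\to\G$ having the following property. For every Lipschitz $f:U\to\He$ and $\mu$-almost every $x\in V$, there is a unique homogeneous homomorphism $L:\G\to\He$ with
\[
d_{\He}\big(f(y),f(x)L(\varphi(x)^{-1}\varphi(y))\big)=o(d(x,y))\qquad\text{as }U\ni y\to x.
\]
\end{definition}

In this situation $(V,\pi\circ\varphi)$ is an $n_1$-dimensional chart in the sense of Cheeger \cite[Remark 2.1]{ALM}. Thus \cite[Theorem 6.6]{BateJAMS} gives the next statement, which is contained in \cite[Theorem 1.2]{ALM}.

\begin{proposition}\label{prop:charts}
If $(U,d,\mu)$ is a $(\G,\He)$-differentiability space, then $\mu$-almost all of $U$ is covered by countably many Borel sets $V_i$ such that $\mu\llcorner V_i$ has $n_1$ $\varphi_i$-independent Alberti representations for some Lipschitz map $\varphi_i:V_i\to\G$.
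\end{proposition}

\begin{definition}[David's condition, \cite{BateLi,ALM}]
A Borel set $U$ satisfies \emph{David's condition} for a Lipschitz map $\varphi:U\to\G$ if, for every $\eps>0$ and $\mu$-almost every $x\in U$, there are rational numbers $b,R>0$ such that
\begin{equation}\label{eq:David}
\Le\big(B(\varphi(x),br)\setminus\varphi(U\cap B(x,r))\big)\le\eps(br)^Q\qquad\text{for all }0<r<R.
\end{equation}
\end{definition}

\subsection{Densities and fibres}
Let $\nu$ be a Radon measure on $X$. If $\Theta^{Q,*}(\nu,\cdot)>t$ on a Borel set $A$, then $t\Ha^Q(A)\le C_Q\nu(A)$, by the $5r$-covering lemma and outer regularity; see \cite[2.10.19]{Federer}. We use three standard consequences.
\begin{itemize}
\item[(D1)] On $\{\Theta^{Q,*}(\nu,\cdot)>0\}$, the measure $\Ha^Q$ is $\sigma$-finite and absolutely continuous with respect to $\nu$.
\item[(D2)] $\Theta^{Q,*}(\nu,\cdot)<\infty$ holds $\Ha^Q$-almost everywhere.
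\item[(D3)] If $A$ is Borel, then $\nu(B(x,r)\setminus A)=o(r^Q)$ for $\Ha^Q$-almost every $x\in A$.
\end{itemize}

\begin{lemma}\label{lem:basic}
Let $A\subset X$ be Borel and $\varphi:A\to\G$ Lipschitz.
\begin{itemize}
\item[(i)] If $\Ha^Q\llcorner A$ is $\sigma$-finite, then $\Le$-almost every fibre of $\varphi$ is countable.
\item[(ii)] If $\Le$-almost every fibre is countable, $\varphi_\sharp(\mu\llcorner A)\ll\Le$ and $\mu(A)>0$, then $\varphi$ is injective on a compact set $K\subset A$ with $\mu(K)>0$.
\item[(iii)] If $\varphi$ is biLipschitz and $\mu\llcorner A\ll\Ha^Q$, then \eqref{eq:twosided} holds on $A$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) follows from the inequality $\int\#(A'\cap\varphi^{-1}(p))\,d\Ha^Q(p)\le(\Lip\varphi)^Q\Ha^Q(A')$ for Borel sets $A'\subset A$, see \cite[2.10.11]{Federer}.

In (ii), after removing a $\mu$-null Borel set, all fibres are countable. By the Lusin--Novikov theorem \cite[Theorem 18.10]{Kechris}, the set $\{(\varphi(x),x):x\in A\}$ is a countable union of Borel graphs over subsets of $\G$. So $A$ is a countable union of Borel sets on which $\varphi$ is injective, and inner regularity gives $K$.

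In (iii), we have $\varphi_\sharp(\mu\llcorner A)=\rho\Le$ for some function $\rho$. With $L:=\Lip(\varphi^{-1})$, we get $\mu(A\cap B(x,r))\ge\int_{B(\varphi(x),r/L)}\rho\,d\Le$. The lower bound follows from Lebesgue's differentiation theorem in $\G$, and the upper bound from (D2).
\end{proof}

\section{Independent Alberti representations imply biLipschitz pieces}\label{sec:pieces}
The goal of this section is the following theorem, which contains the analytic part of Theorems \ref{thm:main} and \ref{thm:structure}.

\begin{theorem}\label{thm:piece}
Let $K\subset X$ be compact with $\mu(K)>0$, and let $\varphi:K\to\G$ be Lipschitz. Suppose that $\mu\llcorner K$ has $n_1$ $\varphi$-independent Alberti representations. Then $\Le(\varphi(K))>0$. If in addition $\varphi$ is injective, then it is biLipschitz on a compact subset of $K$ of positive $\mu$-measure.
\end{theorem}

We first prove the constancy lemma in $\G$. Then we turn the representations into an approximate integration by parts formula, which supplies the hypothesis of that lemma.

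\subsection{Lemmata}

\begin{lemma}[Constancy]\label{lem:constancy}
For every $\eta>0$ there is $\eps\in(0,1)$ with the following property. Let $\nu$ be a finite positive measure on $\G$, and let $M>0$ satisfy $\nu(B(p,5r))\le M$. Suppose that
\[
\Big|\int X_j\psi\,d\nu\Big|\le\eps M\|\nabla\psi\|_\infty\qquad\text{for all $j$ and all }\psi\in C_c^\infty(B(p,5r)).
\]
Then $|\nu-c\Le|(B(p,r))\le\eta M$ for some constant $c\ge0$.
\end{lemma}

\begin{proof}
By translation and scaling, assume $p=0$ and $r=M=1$, and write $B_t:=B(0,t)$. Suppose that the conclusion fails for measures $\nu_k$ and numbers $\eps_k\to0$. Along a subsequence, $\nu_k$ converges weakly* in $B_5$. The limit is annihilated by all the $X_j$, hence by their brackets, so it equals $c\Le$ for some $c\ge0$. By the Hahn--Banach and Riesz theorems there are signed measures $f_{ij}^k$, of total variation at most $\eps_k$, such that $X_j\nu_k=\sum_iX_if_{ij}^k$ in $B_5$.

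Convolve $\nu_k$ and $f_{ij}^k$ on the left with a smooth probability density supported in $B_{t_k}$, where $t_k<1/k$. This operation commutes with the $X_j$. We obtain smooth functions $u_k\ge0$, and smooth functions still denoted by $f^k_{ij}$, such that in $B_4$
\[
X_ju_k=\sum_iX_if_{ij}^k,\qquad\|f^k_{ij}\|_{L^1}\le\eps_k,\qquad u_k\Le\overset{*}{\rightharpoonup}c\Le .
\]
By lower semicontinuity of the total variation, we can take $t_k$ so small that $\|u_k-c\|_{L^1(B_1)}>\eta$.

Let $\chi\in C_c^\infty(B_4)$ equal $1$ on $B_3$. Proposition \ref{prop:CZ} gives
\[
\chi(u_k-c)=\sum_{i,j}\big(X_i(\chi f^k_{ij})\big)*k_j+\sum_jg_j^k*k_j,\qquad g_j^k:=(u_k-c)X_j\chi-\sum_if^k_{ij}X_i\chi.
\]
The first sum tends to $0$ in measure, by the weak type estimate. The measures $g_j^k\Le$ tend weakly* to $0$ and are supported in a fixed compact subset of $B_4\setminus B_3$. Hence the second sum tends to $0$ pointwise on $B_2$. Thus $u_k\to c$ in measure on $B_2$.

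Take $\zeta\in C_c(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Since $0\le(c-u_k)_+\le c$,
\[
\int\zeta|u_k-c|\,d\Le=\int\zeta(u_k-c)\,d\Le+2\int\zeta(c-u_k)_+\,d\Le\longrightarrow0.
\]
This is a contradiction.
\end{proof}

The operator $D$ in the next lemma is the derivation that Schioppa \cite{Schioppa} associates with a representation.

\begin{lemma}\label{lem:derivation}
Let $K\subset X$ be compact and $\varphi:K\to\G$ Lipschitz. Suppose that $\mu\llcorner K$ has an Alberti representation in the $\varphi$-direction of a cone $C$. Then there are a bounded Borel map $v:K\to C\setminus\{0\}$ and a linear map $D$ from the Lipschitz functions on $K$ to $L^\infty(\mu\llcorner K)$ such that:
\begin{itemize}
\item[(i)] $|DF|\le2\Lip F$ and $D(FG)=F\,DG+G\,DF$;
\item[(ii)] $D(\psi\circ\varphi)=\langle\nabla\psi\circ\varphi,v\rangle$ for all $\psi\in C_c^\infty(\G)$;
\item[(iii)] for every $\eps>0$ there are finite measures $\lambda,\theta$ on $K$ with $\lambda(K)\le\eps$ and
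\[
\Big|\int_KDF\,d\mu\Big|\le\Lip F\cdot\lambda(\{F\ne0\})+\|F\|_\infty\,\theta(\{F\ne0\})\quad\text{for all Lipschitz $F$.}
\]
\end{itemize}
\end{lemma}

\begin{proof}
Discard the fragments that miss $K$. Let $\mathfrak m:=\mathbb P\otimes\Le^1$ and $\mathrm{ev}(\gamma,t):=\gamma(t)$. The measure $\int\delta_\gamma\otimes(\gamma^{-1})_\sharp(\mu_\gamma\llcorner K)\,d\mathbb P$, with $\delta_\gamma$ the Dirac mass, is finite and absolutely continuous with respect to $\mathfrak m$. Its density $w\in L^1(\mathfrak m)$ vanishes unless $t\in\gamma^{-1}(K)$, and $\mathrm{ev}_\sharp(w\mathfrak m)=\mu\llcorner K$. Define $DF$ by
\[
DF\cdot\mu\llcorner K=\mathrm{ev}_\sharp\big((F\circ\gamma)'(t)\,w\,\mathfrak m\big),
\]
and let $v:=D(\pi\circ\varphi)$, componentwise. Item (i) follows from the same properties on $\R$, and (ii) from \eqref{eq:chain}. The map $v$ is a conditional expectation of vectors in $C\setminus\{0\}$. The cone $C$ is closed and convex, and the scalar product with its axis is positive on $C\setminus\{0\}$. Hence $v\in C\setminus\{0\}$ almost everywhere.

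We prove (iii). Let $t^-\le t\le t^+$ be the points of the compact set $\gamma^{-1}(K)$ closest to $t$ on either side. If one of them does not exist, set it equal to the other. The maps $\mathrm{ev}^\pm(\gamma,t):=\gamma(t^\pm)$ are Borel. Extend $F\circ\gamma$ to a function $F_\gamma$ on $\R$ that is affine on the bounded gaps of $\gamma^{-1}(K)$ and constant on the unbounded ones. Then $|F_\gamma|\le\|F\|_\infty$ and $|F_\gamma'|\le2\Lip F$. Both $F_\gamma$ and $F_\gamma'$ vanish almost everywhere on $\{F\circ\mathrm{ev}^+=F\circ\mathrm{ev}^-=0\}$.

Let $\tilde w(\gamma,t):=h^{-1}\int_0^hw(\gamma,t+s)\,ds$, with $h$ so small that $\|w-\tilde w\|_{L^1(\mathfrak m)}\le\eps/4$. For almost every $\gamma$ the function $\tilde w(\gamma,\cdot)$ is absolutely continuous and compactly supported, and $\partial_t\tilde w\in L^1(\mathfrak m)$. Therefore
\[
\int_KDF\,d\mu=\int F_\gamma'\,(w-\tilde w)\,d\mathfrak m-\int F_\gamma\,\partial_t\tilde w\,d\mathfrak m.
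\]
It remains to take $\lambda:=2\sum_\pm\mathrm{ev}^\pm_\sharp(|w-\tilde w|\mathfrak m)$ and $\theta:=\sum_\pm\mathrm{ev}^\pm_\sharp(|\partial_t\tilde w|\mathfrak m)$.
\end{proof}

In the following lemma it is essential that $\lambda$ and $\theta$ do not depend on $h$.

\begin{lemma}\label{lem:ibp}
Let $K$ and $\varphi$ be as in Theorem \ref{thm:piece}, with $\varphi$ not necessarily injective. For every $\eps>0$ there are finite measures $\lambda,\theta$ on $\G$, with $\lambda(\G)\le\eps$, such that
\begin{equation}\label{eq:ibp}
\Big|\int_Kh\,(X_j\psi)\circ\varphi\,d\mu\Big|\le\lambda(B)+s(1+\Lip h)\,\theta(B)
\end{equation}
for every $j$, every ball $B\subset\G$ of radius $s\le1$, every $\psi\in C_c^\infty(B)$ with $\|\nabla\psi\|_\infty\le1$, and every $h:K\to[0,1]$ with $\Lip h\le1/s$.
\end{lemma}

\begin{proof}
Let $D_i,v_i$ be given by Lemma \ref{lem:derivation} for the $n_1$ representations. The vectors $v_i(x)$ form a basis of $V_1$, so each $e_j$ is a combination of them with Borel coefficients. Make these coefficients bounded by setting them to zero on a set of small measure, and approximate them in $L^1(\mu\llcorner K)$ by Lipschitz functions $c_{ij}$. In this way we achieve
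\[
\int_K\omega\,d\mu\le\eps/2,\qquad\text{where }\omega:=\sum_j\Big|e_j-\sum_ic_{ij}v_i\Big|.
\]
Below, $C$ depends only on $n_1$, $\varphi$ and the $c_{ij}$. Since $|\psi|\le2s$, the functions $F_{ij}:=c_{ij}\,h\cdot\psi\circ\varphi$ satisfy $\|F_{ij}\|_\infty\le Cs$ and $\Lip F_{ij}\le C$. They vanish outside $\varphi^{-1}(B)$, and
\[
\sum_iD_iF_{ij}=h\Big\langle\nabla\psi\circ\varphi,\sum_ic_{ij}v_i\Big\rangle+(\psi\circ\varphi)\sum_iD_i(c_{ij}h).
\]
Let $\lambda_i,\theta_i$ be measures as in Lemma \ref{lem:derivation}(iii) for $D_i$. Integrating the last identity, we bound the left-hand side of \eqref{eq:ibp} by
\[
\Big(\omega\mu+Cs(1+\Lip h)\mu+C\sum_i(\lambda_i+s\theta_i)\Big)(\varphi^{-1}(B)).
\]
Choose the $\lambda_i$ with $C\sum_i\lambda_i(K)\le\eps/2$. Then $\lambda:=\varphi_\sharp(\omega\,\mu\llcorner K+C\sum_i\lambda_i)$ and $\theta:=C\varphi_\sharp(\mu\llcorner K+\sum_i\theta_i)$ have the required properties.
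\end{proof}

\subsection{Proof of Theorem \ref{thm:piece}}

\begin{proof}
\textbf{Step 1.} We show that $\Le(\varphi(K))>0$. Otherwise $\nu:=\varphi_\sharp(\mu\llcorner K)$ is singular. Normalise it to have mass $1$, and take $\eps$ from Lemma \ref{lem:constancy} with $\eta=5^{-Q}/4$. Apply Lemma \ref{lem:ibp} with $\eps/2$, and fix $r\le1/5$ so small that $\lambda':=\lambda+5r\theta$ has mass at most $\eps$. Put
\[
M(p):=(\nu+\eps^{-1}\lambda')(B(p,5r)).
\]
By \eqref{eq:ibp} with $h=1$, Lemma \ref{lem:constancy} applies at every $p$ with $M(p)>0$. As $\nu$ is singular, we get $\nu(B(p,r))\le\eta M(p)$ for all $p$. Integration in $p$ gives $r^Q\le2\eta(5r)^Q=r^Q/2$, which is absurd.

\medskip
\textbf{Step 2.} From now on $\varphi$ is injective. Step 1 applies to all compact subsets of $K$, so $\varphi_\sharp(\mu\llcorner K)\ll\Le$. After shrinking $K$, the density of this measure is positive on $E:=\varphi(K)$. The inverse $f:E\to K$ of $\varphi$ is continuous. The measure $f_\sharp(\Le\llcorner E)$ has the same null sets as $\mu\llcorner K$, so we may assume that
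\[
\varphi_\sharp(\mu\llcorner K)=\Le\llcorner E.
\]

Let $\eta_0:=2^{-Q}/20$, and take $\eps$ from Lemma \ref{lem:constancy} with $\eta=5^{-Q}\eta_0$. Take $\lambda,\theta$ from Lemma \ref{lem:ibp} with $\lambda(\G)<\eps\Le(E)/4$. Since $\Le$ is doubling, the derivatives of $\lambda$ and $\theta$ with respect to $\Le$ exist and are finite almost everywhere. The derivative of $\lambda$ is less than $\eps/4$ on a subset of $E$ of positive measure. Hence there are a compact set $E_0\subset E$ with $\Le(E_0)>0$, and numbers $N\ge1$ and $r_0>0$, such that for $p\in E_0$ and $r\le r_0$
\begin{equation}\label{eq:good}
\lambda(B(p,5r))\le\frac\eps3(5r)^Q,\qquad\theta(B(p,5r))\le N(5r)^Q,\qquad\Le(B(p,r)\setminus E)\le\eta_0r^Q.
\end{equation}
Set $\Lambda:=15N/\eps$, and assume $r_0\le1/\Lambda$.

\medskip
\textbf{Step 3.} Let $g:K\to\R$ be $1$-Lipschitz. For $p\in E_0$ and $r\le r_0$, let $a(p,r)$ be a median of $g\circ f$ on $E\cap B(p,r)$, and put
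\[
S(p,r):=\{q\in E\cap B(p,r):|g(f(q))-a(p,r)|<\Lambda r\}.
\]
We claim that
\begin{equation}\label{eq:poincare}
\Le(B(p,r)\setminus S(p,r))\le5\eta_0r^Q=\tfrac14(r/2)^Q.
\end{equation}
For either choice of sign, let $h:=\min\{1,(g-a(p,r))_\pm/(\Lambda r)\}$. Then $\varphi_\sharp(h\,\mu\llcorner K)=u\Le$, where $u=h\circ f$ on $E$ and $u=0$ elsewhere. This is where injectivity is used. For $B=B(p,5r)$, the right-hand side of \eqref{eq:ibp} is at most
\[
\Big(\frac\eps3+\Big(5r+\frac5\Lambda\Big)N\Big)(5r)^Q\le\eps(5r)^Q.
\]
Lemma \ref{lem:constancy}, with $M=(5r)^Q$, gives $c\ge0$ such that $\int_{B(p,r)}|u-c|\,d\Le\le\eta_0r^Q$. The function $u$ vanishes on at least half of $B(p,r)$, so $c\le2\eta_0\le1/2$. It follows that $\Le(\{u=1\}\cap B(p,r))\le2\eta_0r^Q$. Adding the estimates for the two signs and the last inequality in \eqref{eq:good}, we obtain \eqref{eq:poincare}.

\medskip
\textbf{Step 4.} Let $p,q\in E_0$ and $2d_c(p,q)\le r\le r_0$. Then $B(q,r/2)\subset B(p,r)$, so \eqref{eq:poincare} shows that $S(p,r)$ meets $S(q,r/2)$. Hence
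\[
|a(p,r)-a(q,r/2)|\le2\Lambda r.
\]
By continuity, $a(p,r)\to g(f(p))$ as $r\to0$. Taking $q=p$ and summing over dyadic scales gives $|a(p,r)-g(f(p))|\le4\Lambda r$. For $p\ne q$ and $r=2d_c(p,q)$ we conclude that
\[
|g(f(p))-g(f(q))|\le4\Lambda r+2\Lambda r+2\Lambda r=16\Lambda\,d_c(p,q).
\]
None of $E_0,r_0,\Lambda$ depends on $g$, so we may choose $g=d(\cdot,f(p))$. Thus $f$ is $16\Lambda$-Lipschitz on every subset of $E_0$ of diameter at most $r_0/2$. Some compact subset of this kind has positive measure, and its image under $f$ is the set we wanted.
\end{proof}

\section{Equivalent criteria for $\G$-rectifiability without density bounds}\label{sec:criteria}
We now deduce the first two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
The first assertion of Theorem \ref{thm:piece} and inner regularity give $\varphi_\sharp(\mu\llcorner U)\ll\Le$. Since $\varphi$ maps $\Ha^Q$-null sets to $\Le$-null sets, (i) follows.

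Let $A\subset U$ be a Borel set that meets almost every fibre in a countable set. By Lemma \ref{lem:basic}(ii) and Theorem \ref{thm:piece}, every Borel subset of $A$ of positive measure contains a compact set of positive measure on which $\varphi$ is biLipschitz. By exhaustion, countably many such sets cover $\mu$-almost all of $A$. Lemma \ref{lem:basic}(iii) then shows that \eqref{eq:twosided} holds on $A$. This proves (iii).

By (D1) and Lemma \ref{lem:basic}(i), the preceding paragraph applies to $A=U^+$. The $\mu$-null remainder is $\Ha^Q$-null, again by (D1). This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (i), and take a covering by compact sets $U_i$ with biLipschitz maps $\varphi_i:U_i\to\G$. Then $\Ha^Q(U_i)<\infty$ and $(\varphi_i)_\sharp(\mu\llcorner U_i)\ll\Le$. Lemma \ref{lem:basic}(iii) gives \eqref{eq:twosided}. A Lipschitz map from a measurable subset of $\G$ to a Carnot group has a unique Pansu differential almost everywhere \cite{Pansu,Magnani}. Applied on $\varphi_i(U_i)$, this gives (ii). The Lebesgue density theorem for $\varphi_i(U_i)$ gives (v).

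The implication (ii)$\Rightarrow$(iii) is obvious, and (iii)$\Rightarrow$(iv) is Proposition \ref{prop:charts}. Under (iv), the measure $\mu$ is concentrated on a Borel set of $\sigma$-finite $\Ha^Q$-measure, by (D1). Intersecting the $U_i$ with this set and using Lemma \ref{lem:basic}(i), we get (vi). This is the only use of the density hypothesis, which justifies the last sentence of the theorem. The implication (vi)$\Rightarrow$(i) follows from Theorem \ref{thm:structure}.

It remains to prove (v)$\Rightarrow$(i). Let $U$ be a set of the covering and $\varphi$ its map, and let $K\subset U$ be compact. Since $\mu\ll\Ha^Q$, property (D3) for $\nu=\Ha^Q\llcorner U$ shows that
\[
\Le\big(\varphi((U\setminus K)\cap B(x,r))\big)=o(r^Q)\qquad\text{for $\mu$-almost every $x\in K$.}
\]
So $K$ also satisfies David's condition. In particular $\Le(\varphi(K))>0$ whenever $\mu(K)>0$, that is, $\varphi_\sharp(\mu\llcorner U)\ll\Le$. By Lemma \ref{lem:basic} and exhaustion, it suffices to find a biLipschitz piece of positive measure in $K$ when $\mu(K)>0$ and $\varphi$ is injective on $K$.

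Let $\eps:=2^{-Q-2}$. Choose $b,R$ such that the set $K'$ of points of $K$ satisfying \eqref{eq:David}, with $K$ in place of $U$, is not $\mu$-null. Let $x,y\in K'$ be distinct, and suppose that $r:=2d_c(\varphi(x),\varphi(y))/b<R$. The ball $B(\varphi(x),br/2)$ lies in both $B(\varphi(x),br)$ and $B(\varphi(y),br)$, and its measure exceeds $2\eps(br)^Q$. Hence $\varphi(K\cap B(x,r))$ meets $\varphi(K\cap B(y,r))$. By injectivity,
\[
d(x,y)\le2r=4b^{-1}d_c(\varphi(x),\varphi(y)).
\]
So $\varphi$ is biLipschitz on the closure of every subset of $K'$ of small enough diameter, and one of these has positive measure.
\end{proof}

\section{Heisenberg tangents do not imply rectifiability}\label{sec:example}
In this section we prove Theorem \ref{thm:example}. The distance $d$ will be a limit of smooth contact sub-Riemannian distances. We first introduce these, together with a measure of how close they are to $\He^1$ at a given point and scale. Lemma \ref{lem:obstruction} shows that a single perturbation obstructs biLipschitz maps that are almost affine. Proposition \ref{prop:insert} inserts many copies of the perturbation at a small scale, and the proof of the theorem iterates it.

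\subsection{Connections}
Write $\pi(x,y,z):=(x,y)$, and let $\Le^3$ be Lebesgue measure. For a smooth map $\sigma=(a,b):\R^3\to\R^2$, put
\[
X_\sigma:=\partial_x+a\partial_z,\qquad Y_\sigma:=\partial_y+b\partial_z,\qquad\kappa_\sigma:=X_\sigma b-Y_\sigma a,
\]
so that $[X_\sigma,Y_\sigma]=\kappa_\sigma\partial_z$. We call $\sigma$ a \emph{connection} if $\kappa_\sigma>0$ and $\partial_z\sigma$ is bounded.

A \emph{$\sigma$-lift} of a Lipschitz planar curve $\gamma$ is a curve $(\gamma,z)$ with $z'=\langle\sigma(\gamma,z),\gamma'\rangle$. For a connection, there is exactly one lift for each initial value of $z$. Let $d_\sigma(p,q)$ be the infimum of the lengths of the planar curves that have a lift from $p$ to $q$. This is the sub-Riemannian distance with orthonormal frame $X_\sigma,Y_\sigma$. It is a length distance inducing the usual topology, and its Lipschitz curves are the lifts. We also put $\mu_\sigma:=\kappa_\sigma^{-1}\Le^3$.

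The connection $\sigma_0:=(0,x)$ gives $\He^1$, with product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy')$. In the rest of the paper $d_0:=d_{\sigma_0}$, $B_R:=B_{d_0}(0,R)$ and $v:=\Le^3(B_1)$. A connection is \emph{admissible} if it equals $\sigma_0$ outside a compact set. Its distance is then proper.

A \emph{fibred chart at $(p,s)$}, where $p\in\R^3$ and $s>0$, is a map
\[
\Phi(x,y,z)=p+(sx,\,sy,\,cz+P(x,y)),
\]
with $c>0$ and $P$ a polynomial vanishing at $0$. Compositions of fibred charts are fibred charts, and their scales multiply. Put $\Phi^*\sigma:=c^{-1}(s\,\sigma\circ\Phi-\nabla P)$. Then $\Phi$ sends $\Phi^*\sigma$-lifts to $\sigma$-lifts, and
\begin{equation}\label{eq:scaling}
\kappa_{\Phi^*\sigma}=\frac{s^2}{c}\,\kappa_\sigma\circ\Phi,\qquad d_\sigma(\Phi(u),\Phi(u'))=s\,d_{\Phi^*\sigma}(u,u'),\qquad\mu_\sigma(\Phi(A))=s^4\mu_{\Phi^*\sigma}(A).
\end{equation}

\begin{definition}[Flatness]
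With the infimum taken over the fibred charts at $(p,s)$, let
\[
\fl(\sigma,p,s):=\inf_\Phi\Big(\sup_{B_{10}}|\Phi^*\sigma-\sigma_0|+|\mu_{\Phi^*\sigma}(B_1)-v|\Big).
\]
\end{definition}

\begin{definition}[Bump]\label{def:bump}
A \emph{bump} is a map $\tau\in C_c^\infty(B_1;\R^2)$ such that $\sigma_0+\tau$ is a connection and:
\begin{itemize}
\item[(i)] $\mu_{\sigma_0+\tau}(B_1)=v$;
\item[(ii)] some closed Lipschitz planar curve with $\oint x\,dy=0$ has a $(\sigma_0+\tau)$-lift that is not closed.
\end{itemize}
\end{definition}

There are bumps of arbitrarily small $C^2$ norm. This is Proposition \ref{prop:bump} in the appendix.

\subsection{Lemmata}

\begin{lemma}[Normal charts]\label{lem:normal}
For every connection $\sigma$ there are fibred charts $\Phi_{p,s}$ at $(p,s)$, with $c=s^2\kappa_\sigma(p)$, such that for every $R\ge10$ and $s\le1/C$
\[
\|\Phi_{p,s}^*\sigma-\sigma_0\|_{C^2(B_R)}+|\mu_{\Phi_{p,s}^*\sigma}(B_1)-v|\le Cs.
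\]
Here $C$ depends only on $R$ and on upper bounds for $1/\kappa_\sigma(p)$ and for the $C^2$ norm of $\sigma$ on the Euclidean unit ball about $p$.
\end{lemma}

\begin{proof}
Define $\Phi_{p,1}$ by $c=\kappa_\sigma(p)$ and
\[
P=ax+by+\tfrac12(X_\sigma a)x^2+(Y_\sigma a)xy+\tfrac12(Y_\sigma b)y^2,
\]
with all coefficients evaluated at $p$. Then $e:=\Phi_{p,1}^*\sigma-\sigma_0$ vanishes at $0$, together with $\partial_xe$ and $\partial_ye$. For $\Phi_{p,s}:=\Phi_{p,1}\circ\delta_s$ we have
\[
(\Phi_{p,s}^*\sigma-\sigma_0)(x,y,z)=s^{-1}e(sx,sy,s^2z).
\]
Taylor's formula gives the $C^2$ bound. That bound yields $\kappa_{\Phi_{p,s}^*\sigma}=1+O(s)$ on $B_1$, which controls the measure.
\end{proof}

The next lemma is an elementary case of the stability of Carnot--Carath\'eodory distances; compare \cite{ALN}.

\begin{lemma}\label{lem:stable}
Let $\sigma$ be admissible, and let $\sigma_j$ be connections converging to $\sigma$ uniformly on $B_{d_\sigma}(0,5R)$. Then $d_{\sigma_j}\to d_\sigma$ uniformly on pairs of points of $\overline B_{d_\sigma}(0,R)$.
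\end{lemma}

\begin{proof}
Let $p_j\to p$ and $q_j\to q$ in the closed ball. The $\sigma$-lifts from $p_j$ of planar curves of length at most $3R$ stay in $\overline B_{d_\sigma}(0,4R)$. By Gr\"onwall's lemma, their $\sigma_j$-lifts differ from them by $o(1)$, uniformly in the curve.

Take planar curves of length $d_\sigma(p,q)+o(1)$ whose $\sigma$-lifts join $p_j$ to $q_j$. Fix a small $h>0$, and append a square loop of signed area $t\in[-h^2,h^2]$. The $\sigma$-lift now ends at height $\kappa_\sigma(q_j)t+O(h^3)$ above $q_j$. So, for large $j$, the $\sigma_j$-lift ends above $q_j$ when $t=h^2$, and below it when $t=-h^2$. By continuity, it ends at $q_j$ for some $t$. Thus $\limsup_j d_{\sigma_j}(p_j,q_j)\le d_\sigma(p,q)+4h$, and $h$ is arbitrary.

For the opposite inequality, take almost minimising planar curves for $d_{\sigma_j}(p_j,q_j)$. Their lengths are at most $3R$ for large $j$, so the endpoints of their $\sigma$-lifts from $p_j$ tend to $q$.
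\end{proof}

We will often combine this lemma with the following observation. Let $\rho$ be a length distance inducing the usual topology, with $|\rho-d_\sigma|\le\omega$ on pairs of points of $\overline B_{d_\sigma}(0,R)$. A curve that leaves a ball crosses its boundary, and so
\begin{equation}\label{eq:balls}
B_\rho(0,t-\omega)\subset B_{d_\sigma}(0,t)\subset B_\rho(0,t+\omega)\qquad\text{for }\omega<t\le R.
\end{equation}

\begin{lemma}[Obstruction]\label{lem:obstruction}
For every bump $\tau$ and every $L\ge1$, the following holds for all sufficiently large $R$. Let $\sigma$ be a connection and $\rho$ a length distance on $\R^3$ inducing the usual topology, with
\[
|\sigma-\sigma_0-\tau|\le1/R\ \text{ on }B_R,\qquad|\rho-d_\sigma|\le1/R\ \text{ on }B_R\times B_R.
\]
Let $0\in K\subset\He^1$, and let $f:K\to(\R^3,\rho)$ be $L$-biLipschitz with $\rho(f(0),0)\le1$. Let $F:\He^1\to\R^2$ be an $L$-Lipschitz extension of $\pi\circ f$, and put $G:=(F,\dist(\cdot,K))$. Then
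\[
\int_{B_R}|G-A\circ\pi|\,d\Le^3>1/R\qquad\text{for every affine }A:\R^2\to\R^3.
\]
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $R_j\to\infty$. By Lemma \ref{lem:stable}, $\rho_j\to d_{\sigma_0+\tau}$ locally uniformly. By \eqref{eq:balls}, the $\rho_j$-balls about $0$ of any fixed radius eventually lie in a fixed compact set. Along a subsequence, $G_j$ converges locally uniformly. The limit is an $L^1_{\rm loc}$ limit of affine functions of $\pi$, so it is itself an affine function of $\pi$. Its last component is nonnegative and vanishes at $0$, hence it vanishes identically. Thus $\dist(\cdot,K_j)\to0$ locally uniformly.

By the Arzel\`a--Ascoli argument, a subsequence of the $f_j$ converges to an $L$-biLipschitz embedding $f:\He^1\to(\R^3,d_{\sigma_0+\tau})$. It satisfies $\pi\circ f=A\circ\pi$ for an affine map $A$ of the plane. So $f$ sends $\sigma_0$-lifts of any curve $\gamma$ to $(\sigma_0+\tau)$-lifts of $A\circ\gamma$. Lifts of constant curves are constant and $f$ is injective, so $A$ is invertible. Every point is the endpoint of a lift starting at $f(0)$, so $f$ is onto.

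Let $\gamma$ be the loop in Definition \ref{def:bump}(ii), with a lift that starts at $p$ and is not closed. The loop $A^{-1}\circ\gamma$ has zero signed area, so its $\sigma_0$-lift from $f^{-1}(p)$ is closed. The image of this lift under $f$ is the lift of $\gamma$ from $p$, a contradiction.
\end{proof}

\begin{proposition}[Inserting bumps]\label{prop:insert}
There are absolute constants $\eps_0,R_0,C_0>0$ with the following property. Let $\sigma$ be admissible, with normal charts $\Phi_{p,s}$. Let $\Omega\subset\R^3$ be compact, $R\ge R_0$, and let $\tau$ be a bump with $\eps:=\|\tau\|_{C^2}\le\eps_0$. Then for all small $r>0$ there are an admissible connection $\sigma^r$ and a finite set $\mathcal N^r\subset\Omega$ such that:
\begin{itemize}
\item[(i)] $\sigma^r\to\sigma$ uniformly as $r\to0$, and $\max_{q\in\mathcal N^r}\|\Phi_{q,r}^*\sigma^r-\sigma_0-\tau\|_{C^2(B_R)}\to0$;
\item[(ii)] if $\fl(\sigma,\cdot,\cdot)<\eta$ on a compact subset of $\R^3\times(0,\infty)$, then $\fl(\sigma^r,\cdot,\cdot)<\eta$ on that set for all small $r$;
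\item[(iii)] there is $s_*>0$ such that $\fl(\sigma^r,p,s)<C_0\sqrt\eps$ whenever $p\in\Omega$ and $r,s\le s_*$;
\item[(iv)] with respect to $d_{\sigma^r}$, the set $\mathcal N^r$ is $3Rr$-separated and $5Rr$-dense in $\Omega$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $R_0\ge10$ so that $B_{R_0}$ contains the Euclidean unit neighbourhood of $B_4$. By Lemmata \ref{lem:normal} and \ref{lem:stable},
\begin{equation}\label{eq:blowup}
d_{\Phi_{q,r}^*\sigma}\to d_0\quad\text{locally uniformly as $r\to0$, uniformly in }q\in\Omega.
\end{equation}
Let $\mathcal N^r$ be a maximal $4Rr$-separated subset of $(\Omega,d_\sigma)$. For small $r$, the sets $\Phi_{q,r}(B_R)\subset B_{d_\sigma}(q,2Rr)$, $q\in\mathcal N^r$, are disjoint. Define
\[
\sigma^r:=\sigma+\sum_{q\in\mathcal N^r}r\,\kappa_\sigma(q)\,\tau\circ\Phi_{q,r}^{-1}.
\]
We call the sets $\Phi_{q,r}(B_1)$ \emph{cells}. On $B_R$ we have $\Phi_{q,r}^*\sigma^r=\Phi_{q,r}^*\sigma+\tau$, so (i) follows from Lemma \ref{lem:normal}. By \eqref{eq:scaling}, $(\kappa_{\sigma^r}/\kappa_\sigma)\circ\Phi_{q,r}\to\kappa_{\sigma_0+\tau}$ on $B_1$, uniformly. Hence, for small $r$, $\sigma^r$ is an admissible connection and
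\begin{equation}\label{eq:ratio}
|\kappa_\sigma/\kappa_{\sigma^r}-1|\le C\eps\quad\text{on }\R^3,
\end{equation}
with an absolute constant $C$.

\emph{Proof of (ii).} The measures $\mu_{\sigma^r}$ and $\mu_\sigma$ agree outside the cells. By Definition \ref{def:bump}(i), the ratio of the masses that they give to a cell tends to $1$, uniformly. The diameters of the cells tend to $0$, so $\mu_{\sigma^r}\to\mu_\sigma$ weakly*. The densities are uniformly bounded, by \eqref{eq:ratio}.

Let $r_j\to0$ and $(p_j,s_j)\to(p,s)$ with $s>0$. Let $\Phi$ be a fibred chart at $(p,s)$, and let $\Phi_j$ be the chart at $(p_j,s_j)$ with the same $c$ and $P$. Then $\Phi_j^*\sigma^{r_j}\to\Phi^*\sigma$ uniformly on $B_{10}$. Since $\Le^3(\partial B_1)=0$, also $\mu_{\sigma^{r_j}}(\Phi_j(B_1))\to\mu_\sigma(\Phi(B_1))$. Therefore $\limsup_j\fl(\sigma^{r_j},p_j,s_j)\le\fl(\sigma,p,s)$, and (ii) follows by compactness.

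\emph{Proof of (iii).} Let $p\in\Omega$ and let $r,s$ be small. If the cell of $q$ meets $\Phi_{p,s}(B_{10})$, then $\kappa_\sigma(q)\le2\kappa_\sigma(p)$. Thus
\begin{equation}\label{eq:C0}
\sup_{B_{10}}|\Phi_{p,s}^*\sigma^r-\Phi_{p,s}^*\sigma|\le2\eps\,r/s.
\end{equation}
Suppose that $s\ge\sqrt\eps\,r$, or that $\Phi_{p,s}(B_{10})$ meets no cell. Then the left-hand side of \eqref{eq:C0} is at most $2\sqrt\eps$. Together with Lemma \ref{lem:normal} and \eqref{eq:ratio}, this gives
\[
\fl(\sigma^r,p,s)\le C_{\sigma,\Omega}\,s+2\sqrt\eps+C\eps,
\]
which suffices once $C_{\sigma,\Omega}\,s_*\le\sqrt\eps$.

In the remaining case, $s<\sqrt\eps\,r$ and $\Phi_{p,s}(B_{10})$ meets the cell of some $q$. If $\eps_0$ is small, \eqref{eq:blowup} gives $d_\sigma(p,q)\le11s+2r\le3r$. By \eqref{eq:balls}, $p=\Phi_{q,r}(u)$ with $u\in B_4$. By (i), the connection $\sigma':=\Phi_{q,r}^*\sigma^r$ satisfies absolute bounds for $\|\sigma'\|_{C^2(B_{R_0})}$ and $1/\kappa_{\sigma'}(u)$. Lemma \ref{lem:normal} therefore applies with an absolute constant, and for small $\eps_0$
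\[
\fl(\sigma^r,p,s)=\fl(\sigma',u,s/r)\le Cs/r<C\sqrt\eps .
\]

\emph{Proof of (iv).} Let $q\in\mathcal N^r$ and $s:=4Rr$. For small $r$, by \eqref{eq:C0}, both $\Phi_{q,s}^*\sigma$ and $\Phi_{q,s}^*\sigma^r$ are within $\eps_0$ of $\sigma_0$ on $B_{10}$. If $\eps_0$ is small, Lemma \ref{lem:stable} shows that both of their distances are within $1/10$ of $d_0$ on $\overline B_2$. By \eqref{eq:balls},
\[
B_{d_\sigma}(q,s)\subset B_{d_{\sigma^r}}(q,5s/4),\qquad B_{d_{\sigma^r}}(q,3s/4)\subset B_{d_\sigma}(q,s).
\]
Now (iv) follows from the choice of $\mathcal N^r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}

\begin{proof}
\textbf{Step 1: the construction.} Choose bumps $\tau_n$ with $\eps_n:=\|\tau_n\|_{C^2}\le\eps_0/n$, for $n\geq1$. Choose integers $R_n\ge\max\{n,R_0\}$ for which Lemma \ref{lem:obstruction} holds with $\tau=\tau_n$ and $L=n$. Split the positive integers into consecutive blocks $I_1,I_2,\dots$ with
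\[
\#I_n=R_n^{17}.
\]
For $k\in I_n$, put $n(k):=n$, $\eta_k:=C_0\sqrt{\eps_n}$ and $\Omega_k:=[-k,k]^3$. Note that $\eta_k\to0$.

We define admissible connections $\sigma_k$, with distances $d_k$, starting from $\sigma_0$ and from $r_0=s_0=m_0=1$. At stage $k\in I_n$, apply Proposition \ref{prop:insert} to $\sigma_{k-1}$, $\Omega_k$, $R_n$ and $\tau_n$. First fix $s_k:=\min\{s_*,s_{k-1}/2\}$. Then choose $r_k\le s_k$, and put $\sigma_k:=(\sigma_{k-1})^{r_k}$ and $\mathcal N_k:=\mathcal N^{r_k}$. Write $\Phi^k_q$ for the normal chart of $\sigma_{k-1}$ at $(q,r_k)$. We take $r_k$ so small that the following hold.
\begin{itemize}
\item[(a)] $\fl(\sigma_k,p,s)<\eta_j$ whenever $1\le j<k$, $p\in\Omega_j$ and $s_{j+1}\le s\le s_j$.
\item[(b)] $|\sigma_k-\sigma_{k-1}|\le2^{-k}$ on $\R^3$, and $|d_k-d_{k-1}|\le2^{-k}\min_{j<k}m_j$ on $\Omega_{k+1}\times\Omega_{k+1}$.
\item[(c)] $100R_nr_k\le r_{k-1}$. For $q\in\mathcal N_k$, we have $\Phi_q^k(B_{R_n})\subset\Omega_{k+1}$ and $|(\Phi_q^k)^*\sigma_k-\sigma_0-\tau_n|\le1/R_n$ on $B_{R_n}$.
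\end{itemize}
We end the stage by setting
\[
m_k:=\min\Big\{r_k/R_n,\ \min\{d_k(p,q):p,q\in\Omega_k,\ |p-q|\ge1/k\}\Big\}>0.
\]
These choices are possible. The inequalities in (a) hold for $\sigma_{k-1}$: by induction if $j<k-1$, and by Proposition \ref{prop:insert}(iii) at the previous stage if $j=k-1$. They persist by Proposition \ref{prop:insert}(ii). Conditions (b) and (c) follow from Proposition \ref{prop:insert}(i) and Lemma \ref{lem:stable}.

By (b), $d_k$ converges locally uniformly to a continuous pseudodistance $d$, and
\begin{equation}\label{eq:tail}
|d-d_k|\le m_k/2\quad\text{on }\Omega_{k+1}\times\Omega_{k+1},\qquad k\ge1.
\end{equation}
The definition of $m_k$ shows that $d$ is a distance. Since $|\sigma_k-\sigma_0|\le1$, the $d_k$-balls of given centre and radius lie in a compact set independent of $k$. Hence $d$ is proper and induces the usual topology. Midpoints pass to the limit, so $d$ is geodesic. The projection $\pi$ is $1$-Lipschitz for $d$. Finally, by \eqref{eq:tail} and Proposition \ref{prop:insert}(iv), for $k\in I_n$
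\begin{equation}\label{eq:net}
\mathcal N_k\text{ is $2R_nr_k$-separated and $6R_nr_k$-dense in }(\Omega_k,d).
\end{equation}

\medskip
\textbf{Step 2: tangents and density.} Fix $\omega\in(0,1/4)$ and a compact set $\Omega$. By Lemma \ref{lem:stable} there is $\eta\in(0,\omega)$ such that every connection within $\eta$ of $\sigma_0$ on $B_{10}$ has distance within $\omega$ of $d_0$ on $\overline B_2$. By (a), there is $\bar s>0$ such that, for $p\in\Omega$ and $s\le\bar s$, we have $\fl(\sigma_k,p,s)<\eta$ for all large $k$.

For such $p,s,k$, we use \eqref{eq:scaling} and \eqref{eq:balls}. They show that the closed unit ball about $p$ for $d_k/s$ is within pointed Gromov--Hausdorff distance $C\omega$ of $\overline B_1$, and that
\[
\mu_{\sigma_k}(B_{d_k}(p,(1-\omega)s))\le(v+\omega)s^4,\qquad\mu_{\sigma_k}(B_{d_k}(p,(1+\omega)s))\ge(v-\omega)s^4.
\]
Let $k\to\infty$ in the first statement. As $\omega$ is arbitrary, the closed unit balls about $p$ for $d/s$ converge to $\overline B_1$ as $s\to0$. Since $\He^1$ has dilations, this proves (ii).

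The upper bound shows that the measures $\mu_{\sigma_k}$ are locally uniformly bounded. Let $\mu$ be a weak* limit of a subsequence. Then, for $p\in\Omega$ and $s\le\bar s$,
\[
\mu(B_d(p,(1-2\omega)s))\le(v+\omega)s^4,\qquad\mu(\overline B_d(p,(1+2\omega)s))\ge(v-\omega)s^4.
\]
This proves (i).

\medskip
\textbf{Step 3: there are no biLipschitz pieces.} BiLipschitz maps between subsets of complete spaces extend to the closures. So it suffices to prove that $\mu(E)=0$ when $E=f(K)$, with $K\subset\He^1$ nonempty and compact and $f:K\to(\R^3,d)$ biLipschitz. Extend $\pi\circ f$ to a Lipschitz map $F:\He^1\to\R^2$. Fix $L\ge1$ such that $f$ is $L$-biLipschitz and $F$ is $L$-Lipschitz. Let $G$ be a compactly supported Lipschitz map that equals $(F,\dist(\cdot,K))$ on the unit neighbourhood of $K$. In this step, the constants $C$ do not depend on $n$ or $k$.

Take $n\ge L$ so large that $E\subset\Omega_k$ for all $k\in I_n$, and write $R:=R_n$. For $k\in I_n$ put
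\[
\mathcal P_k:=\{q\in\mathcal N_k:r_k<d(q,E)\le6Rr_k\},\qquad\mathcal P_k':=\{q\in\mathcal N_k:d(q,E)\le r_k\}.
\]
By \eqref{eq:net}, the closed balls of radius $6Rr_k$ centred in $\mathcal P_k\cup\mathcal P'_k$ cover $E$. Hence (i) gives
\begin{equation}\label{eq:count}
\mu(E)\le CR^4(\#\mathcal P_k+\#\mathcal P_k')\,r_k^4.
\end{equation}

The balls $B_d(q,r_k/2)$, $q\in\mathcal P_k$, are disjoint and lie in $\{r_k/2<d(\cdot,E)<7Rr_k\}$. By (c), these layers are disjoint for different $k\in I_n$, and they lie in the unit neighbourhood of $E$. So (i) gives
\begin{equation}\label{eq:far}
\sum_{k\in I_n}\#\mathcal P_k\,r_k^4\le C.
\end{equation}

For $q\in\mathcal P_k'$, choose $p_q\in K$ with $d(f(p_q),q)\le r_k$, and write $\Phi:=\Phi_q^k$. We apply Lemma \ref{lem:obstruction} to the connection $\Phi^*\sigma_k$, the distance $r_k^{-1}d(\Phi(\cdot),\Phi(\cdot))$, and the maps
\[
u\mapsto\Phi^{-1}\big(f(p_q\cdot\delta_{r_k}u)\big),\qquad u\mapsto r_k^{-1}\big(F(p_q\cdot\delta_{r_k}u)-\pi(q)\big).
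\]
The hypotheses hold by (c) and \eqref{eq:tail}. After scaling back, the conclusion reads
\[
\int_{B(p_q,Rr_k)}|G-A\circ\pi|\,d\Le^3>r_k^5/R\qquad\text{for every affine $A$.}
\]
Therefore $\beta_G\ge C^{-1}R^{-6}$ on $B(p_q,r_k/L)\times[2Rr_k,4Rr_k]$. For fixed $k$, the points $p_q$ are $2r_k/L$-separated, by \eqref{eq:net}. Together with (c), this shows that these product sets are disjoint as $k\in I_n$ and $q\in\mathcal P_k'$ vary. Theorem \ref{thm:FO} now gives
\begin{equation}\label{eq:near}
\sum_{k\in I_n}\#\mathcal P_k'\,r_k^4\le CR^{12}.
\end{equation}
Summing \eqref{eq:count} over $k\in I_n$ and using \eqref{eq:far} and \eqref{eq:near}, we obtain $R_n^{17}\mu(E)\le CR_n^{16}$. Letting $n\to\infty$ gives $\mu(E)=0$, which proves (iii).

\medskip
\textbf{Step 4: the conjecture.} Let $X=E$ be a closed $d$-ball of positive radius whose boundary is $\mu$-null. Then $0<\Ha^4(E)<\infty$. By (i) and (ii), at every interior point $\Ha^4\llcorner E$ has positive lower density, and every measured tangent is $\He^1$ with an Ahlfors regular measure of full support. By (iii), $E$ is not biLipschitz $\He^1$-rectifiable.
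\end{proof}

\section{Sharpness of the results and open questions}
We end with two comments on the hypotheses and a question.

\begin{remark}[A size condition is needed]\label{rem:sharp}
Let $Z$ be a Cantor set of upper box dimension zero, with a non-atomic probability measure $\nu$. Let $X:=\overline B(0,1)\times Z$, where the ball is taken in $\G$, and let $\mu:=\Le\otimes\nu$. Horizontal segments give $n_1$ representations that are independent for the projection onto $\G$, and $X$ has Hausdorff dimension $Q$. However, $\Theta^{Q,*}(\mu,\cdot)=0$ everywhere, so $\mu$ is not $\G$-rectifiable. Thus the hypothesis on the upper density in Theorem \ref{thm:main}(iv) can be neither dropped nor replaced by $\dim_HX=Q$.
\end{remark}

\begin{remark}[Tangents do not produce charts]
Consider the space of Theorem \ref{thm:example}. By Theorem \ref{thm:main}, no subset of positive measure has two representations that are independent for a Lipschitz map into $\He^1$. Likewise, no such subset is an $(\He^1,\He)$-differentiability space, for any Carnot group $\He$.
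\end{remark}

\begin{remark}[Other groups]
Our counterexample uses that contact structures in dimension three are stable under small perturbations. The tangent criterion holds for Abelian groups by \cite{BateInv}. We do not know whether it holds for some non-Abelian Carnot group.
\end{remark}

\section{Appendix: existence of bumps}
We keep the notation of Section \ref{sec:example}, and write $X_0:=\partial_x$ and $Y_0:=\partial_y+x\partial_z$.

\begin{proposition}\label{prop:bump}
There are bumps of arbitrarily small $C^2$ norm.
\end{proposition}

\begin{proof}
\textbf{Step 1: the second variation of the volume.} For a smooth compactly supported map $\tau=(\alpha_1,\alpha_2)$, a direct computation gives
\[
\kappa_{\sigma_0+t\tau}=1+t(X_0\alpha_2-Y_0\alpha_1)+t^2(\alpha_1\partial_z\alpha_2-\alpha_2\partial_z\alpha_1).
\]
For small $t$, put $V(t\tau):=\int(\kappa_{\sigma_0+t\tau}^{-1}-1)\,d\Le^3$. The linear term integrates to zero, so
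\[
V(t\tau)=t^2\mathscr Q(\tau)+O(t^3),\qquad\mathscr Q(\tau):=\int\big((X_0\alpha_2-Y_0\alpha_1)^2-2\alpha_1\partial_z\alpha_2\big)\,d\Le^3.
\]
Let $\tau_+:=(\alpha,0)$, where $\alpha\in C_c^\infty(B_{1/4})$ is nonnegative and $\alpha(0)>0$. Then $\mathscr Q(\tau_+)=\int(Y_0\alpha)^2>0$.

\medskip
\textbf{Step 2: a negative direction.} The function
\[
h:=z-\frac{xy}2+i\Big(1+\frac{x^2+y^2}4\Big)
\]
satisfies $(X_0-iY_0)h=0$, and $|h|$ is comparable to $1+x^2+y^2+|z|$. Write $h^{-2}=\alpha_1+i\alpha_2$. Then $\alpha_1,\alpha_2$ and their derivatives along $X_0$, $Y_0$ and $\partial_z$ belong to $L^2$, and
\[
X_0\alpha_2=Y_0\alpha_1,\qquad Y_0\alpha_2=-X_0\alpha_1.
\]
Multiply $\alpha_1,\alpha_2$ by $\chi\circ\delta_{1/R}$, where $\chi\in C_c^\infty(\R^3)$ equals $1$ near $0$. As $R\to\infty$, the products converge to $\alpha_1,\alpha_2$ in $L^2$, together with these three derivatives. Since $\partial_z=[X_0,Y_0]$, this justifies the integration by parts
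\[
\int\alpha_1\partial_z\alpha_2=\int(Y_0\alpha_1\,X_0\alpha_2-X_0\alpha_1\,Y_0\alpha_2)=\int\big((X_0\alpha_1)^2+(Y_0\alpha_1)^2\big)>0.
\]
Thus $\mathscr Q(\alpha_1,\alpha_2)<0$, and the same holds for the truncated pair when $R$ is large. Composing with left translations and dilations multiplies $\mathscr Q$ by a positive factor. So there is a smooth map $\tau_-$ with $\mathscr Q(\tau_-)<0$, compactly supported in $B_{d_0}((0,\frac34,0),\frac14)$. This ball lies in $B_1\cap\{y>1/2\}$.

\medskip
\textbf{Step 3: balancing.} The supports of $\tau_+$ and $\tau_-$ are disjoint, so $V(t\tau_++t'\tau_-)=V(t\tau_+)+V(t'\tau_-)$. Fix $C$ with $\mathscr Q(\tau_+)+C^2\mathscr Q(\tau_-)<0$. For every small $t>0$, the intermediate value theorem gives $t'\in(0,Ct)$ such that $\tau:=t\tau_++t'\tau_-$ has $V(\tau)=0$. Then $\sigma_0+\tau$ is a connection satisfying Definition \ref{def:bump}(i), and $\|\tau\|_{C^2}=O(t)$.

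It remains to check Definition \ref{def:bump}(ii). Follow the $x$-axis from $(-2,0)$ to $(2,0)$, and return along a path with $\int x\,dy=0$ that stays outside the unit disc. Such a path exists, since a distant loop can correct the integral. Lift this closed curve from $(-2,0,0)$. Along the segment, $dz/dx=t\alpha(x,0,z)\ge0$. The function $z$ cannot vanish identically, because $\alpha(0)>0$, so its final value is positive. Over the return path the connection is $\sigma_0$, and the net change of $z$ is zero. Hence the lift is not closed.
\end{proof}

\end{document}
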